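# Regular Reflection of a Shock by a Steep Wedge for the Full Euler Equations

Claude

*Autonomous unpublished manuscript*

*Keywords:* shock reflection, two-dimensional Riemann problem, transonic shock, sonic arc, vorticity, convex integration.

*Abstract.* We construct global entropy solutions with the pattern of regular reflection for the full Euler equations of a polytropic gas. The adiabatic exponent and the strength of the incident shock are arbitrary, and the half-angle of the wedge is $\pi/2-\varepsilon$ with $\varepsilon$ small. The solutions have a curved transonic shock, a sonic arc, and a rotational, non-isentropic subsonic region, throughout which they are within $O(\varepsilon)$ of the normal reflection. They are self-similar and piecewise classical outside a core of radius $O(\varepsilon t)$ at the tip of the wedge. Inside the core the gas mixes, and the energy for the mixing is drawn from the vortical singularity.

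## 1. Introduction.

We study the reflection of a plane shock by a wedge. Zheng and Zhang [21] named it among the two-dimensional Riemann problems for which no solution was known to exist, and turned to axisymmetric data instead. Regular reflection has since been constructed for model systems [3, 20] and for potential flow, by Chen and Feldman for steep wedges [4] and then in much larger ranges of angles [5, 11].

A curved shock in a real gas produces vorticity and entropy, and potential flow omits both. For the Euler equations, Lighthill [16] solved the problem linearized at the normal reflection. Serre [19] observed that the vorticity of a self-similar solution must become singular, and Chen, Feldman and Xiang [6] proved in the isentropic case that the velocity is not in $H^1$. The full system has a further difficulty, since particles of different entropy converge to the stagnation points and generate more vorticity there. We know of no earlier global solution of the full system with the regular reflection pattern. Convex integration gives solutions of planar Riemann problems [7], but it does so by replacing the classical waves with a turbulent fan.

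Here we construct the pattern for steep wedges. The theorem is stated in Section 8. The shocks, the sonic arc and the subsonic flow are classical, except in a core of radius $O(\varepsilon t)$. In the core the solution is bounded and measurable, and is invariant only under dyadic dilations. We claim neither exact self-similarity there nor uniqueness.

In the intermediate field we solve a degenerate elliptic free boundary problem for the pressure. It is coupled to an incompressible inner flow that carries a small artificial stress. Because of the vortical singularity, the inner flow has very large strain somewhere. The artificial stress therefore extracts more energy than is needed to realize it by oscillations. Convex integration then turns the inner flow into an exact entropy solution.

We use several earlier ideas. The second order equation for the pressure and its maximum principle are found in [19]. The parabolic scaling at the sonic arc comes from [4]. Critical Lorentz bounds for self-similar incompressible vorticity appear in [8, 15], and Lemma 7.1 builds on the argument of [6, 19]. The Appendix follows the methods of [9, 18]. Convex integration with an energy flux was developed in [13, 17].

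## 2. The problem.

Let $\gamma>1$. We consider
$$\rho_t+\operatorname{div}(\rho u)=0,\quad (\rho u)_t+\operatorname{div}(\rho u\otimes u)+\nabla p=0,\quad E_t+\operatorname{div}((E+p)u)=0,\tag{2.1}$$
$$(\rho s)_t+\operatorname{div}(\rho su)\ge0,\tag{2.2}$$
where $E=\frac12\rho|u|^2+\frac p{\gamma-1}$ and $s=\log((\gamma p)^{1/\gamma}/\rho)$. The sound speed is $c=\sqrt{\gamma p/\rho}$.

By symmetry we work in the sector $\Lambda=\{\pi/2-\varepsilon<\arg X<\pi\}$. We call its two sides, the wedge and the axis, the *walls*. Initially the gas is in a state (0) at rest for $X_1>0$, and in a state (1) with $u_1=|u_1|e_1$ for $X_1<0$. These states are joined by a compressive shock of speed $\xi_0>0$.

An *entropy solution* is a bounded $(\rho,u,p)$, with $\rho$ and $p$ bounded away from zero, which satisfies the weak forms of (2.1–2) with these data. Test functions need not vanish at $t=0$ or on the walls. For the momentum they must be tangent to the walls.

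Put $\xi=X/t=(\xi_1,\eta)$, $r=|\xi|$ and $w=u-\xi$. Classical self-similar solutions satisfy
$$w\cdot\nabla u+\nabla p/\rho=0,\qquad w\cdot\nabla s=0,\qquad \operatorname{div}u+w\cdot\nabla p/(\gamma p)=0.\tag{2.3}$$

Throughout, fields are extended across the walls by mirror reflection, and norms refer to the extensions. This encodes the slip condition. Vorticities and stream functions are odd under reflection. The Hölder exponent $\alpha\in(0,1/6]$ is fixed in Section 5.

## 3. Far-field solutions.

Consider a shock $\xi_1=f(\eta)$ with state (1) on its left. Write $f'=\tan\phi$, $\nu=(\cos\phi,-\sin\phi)$, $\tau=(\sin\phi,\cos\phi)$ and $\sigma=(u_1-\xi)\cdot\nu$. The state on its right is
$$u=u_1-j\nu,\quad p=p_1+\rho_1\sigma j,\quad \rho=\frac{\rho_1\sigma}{\sigma-j},\qquad j(\sigma)=\frac2{\gamma+1}\Big(\sigma-\frac{c_1^2}\sigma\Big).\tag{3.1}$$
If $\sigma>c_1$, the entropy increases across the shock, and $m=w\cdot\nu=\sigma-j$ lies in $(0,c)$. The normal reflection is given by $\phi=0$ and $j(\sigma)=|u_1|$. Let $m_0$ be its value of $m$.

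*3.1. State (2).* The incident shock meets the wedge at $A_0=(\xi_0,\xi_0\cot\varepsilon)$. A straight shock through $A_0$ with angle $\phi=\vartheta=k\varepsilon$ produces a velocity $u_2$ parallel to the wedge if
$$j(\sigma)\cos(k\varepsilon-\varepsilon)=|u_1|\cos\varepsilon,\qquad \sigma=(|u_1|-\xi_0)\cos k\varepsilon+\xi_0\cot\varepsilon\,\sin k\varepsilon .$$
The implicit function theorem gives a solution with $k\to k_0=1+m_0/\xi_0$ and $u_2=O(\varepsilon)$. We choose units so that $\rho_2=c_2=1$, and put $P=p_2-p$.

The straight shock first meets the sonic circle $|\xi-u_2|=1$ at a point $A_1$, transversally, with ordinate $\eta_1\to\sqrt{1-m_0^2}$. We seek its continuation from $A_1$ to a point $A_2$ of the axis. Let $\Omega$ be the region bounded by this curve, the walls, and the sonic arc from $A_1$ to the wedge. Outside $\Omega$ the flow consists of the states (0), (1), (2).

*3.2. The condition on a curved shock.* Let $\kappa=\partial_\tau\phi$ and $w_\tau=w\cdot\tau$. Differentiating (3.1) gives
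$$\partial_\tau\sigma=-\kappa w_\tau,\qquad\partial_\tau P=\kappa w_\tau p_\sigma,\qquad \partial_\tau u=\kappa(j_\sigma w_\tau\nu+j\tau).\tag{3.2}$$
The momentum equation then determines $\partial_\nu u$, and we find
$$\operatorname{curl}u=-\kappa w_\tau j^2/(m\sigma),\tag{3.3}$$
$$\rho m\Big(\operatorname{div}u+\frac{w\cdot\nabla p}{\gamma p}\Big)=\Big(1-\frac{m^2}{c^2}\Big)(\partial_\nu P-\kappa G_\nu),\qquad G_\nu=\frac{w_\tau^2(\rho j_\sigma+mp_\sigma/c^2)-\rho mj}{1-m^2/c^2}.\tag{3.4}$$
Thus we require $\nabla P=\kappa G$, where $G=G_\nu\nu+w_\tau p_\sigma\tau$. Eliminating $\kappa$ gives
$$\beta\cdot\nabla P=0,\qquad \beta=-w_\tau p_\sigma\nu+G_\nu\tau .\tag{3.5}$$
Both $G$ and $\beta$ are smooth functions of $(\eta,f,f')$. At the normal reflection $m_0j/(1-m_0^2)=2/(\gamma+1)$, so
$$\beta=\Big(p_\sigma\eta,\ \frac{j_\sigma+m_0p_\sigma}{1-m_0^2}\eta^2-\frac2{\gamma+1}\Big).\tag{3.6}$$
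This field never vanishes. It points into $\Omega$ for $\eta>0$ and is tangent to the shock at $A_2$. With $x=1-|\xi-u_2|$ we have
$$\beta\cdot\nabla x=-\eta_1\Big(j_\sigma-\frac2{\gamma+1}\Big)<0\quad\text{at }A_1.\tag{3.7}$$
These properties persist for even $f$ close to $-m_0$ in $C^2$.

## 4. Intermediate field equations.

*4.1. A modified system.* Let $\zeta=\xi/\varepsilon$ and $\Lambda_a=\{\zeta\in\Lambda:|\zeta|<a\}$. For a large $K$ take smooth functions of $|\zeta|$ as follows:

- $\chi_1$ rises from 0 to 1 on $[K,2K]$;
- $\chi_2$ falls from 1 to 0 on $[3K,4K]$;
- $\chi_3$ rises from 0 to 1 on $[K^2,2K^2]$;
- $\chi_0$ is supported in $(K^2,2K^2)$ and $\int_\Lambda\chi_0\,d\zeta=1$.

The inner velocity is $U(\xi)=\varepsilon V(\zeta)$, where
$$V=\nabla^\perp\psi,\quad\Delta\psi=\omega\ \text{ in }\Lambda_{K^2},\quad\psi=0\ \text{ on the walls},\quad U\cdot e_\theta=u\cdot e_\theta\ \text{ on }|\zeta|=K^2.\tag{4.1}$$

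To define the artificial stress, fix $N=(42\gamma+1)/(\gamma-1)$. Take smooth traceless symmetric matrix fields $Y_1,Y_2,\dots$, compactly supported in the open second quadrant, which are dense in the $L^1$ unit sphere of traceless symmetric fields there. Put
$$R_0=-\delta\sum_{i\le n}\theta_iY_i,\qquad\theta_i=\min\Big\{1,\Big(\int Y_i:\nabla V-N\Big)_+\Big\},\qquad S_0=\operatorname{curl}\operatorname{div}R_0 .\tag{4.2}$$
Here $\delta=\delta(n)>0$ is so small that $(1+|\operatorname{supp}S_0|)\sup|S_0|\le1/n$ for all values of the $\theta_i$. We take $K$ so large that $Y_1,\dots,Y_n$ are supported in $\Lambda_{K/4}$.

Let $\omega_*=e^{\sqrt K}$ and $H(\omega)=\operatorname{sgn}\omega\,\min(|\omega|,\omega_*-1-|\omega|)$. The inner vorticity is to solve
$$(V-\zeta)\cdot\nabla\omega=H(\omega)-S_0,\qquad \omega\,(U-\xi)\cdot e_r=(\operatorname{curl}u)(u-\xi)\cdot e_r\ \text{ on }|\zeta|=K^2.\tag{4.3}$$
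On $2K<|\zeta|<5K$, let $\Pi$ be the function of mean zero whose gradient is the $L^2$ projection of $-(V-\zeta)\cdot\nabla V$ onto gradients.

For a parameter $\mu\in[-\mu_0,\mu_0]$ set
$$W=\chi_1(u+\chi_2U)-\xi,\qquad 1/\hat\rho=1+\chi_3(1/\rho-1),$$
$$F=-(W\cdot\nabla\chi_2)U-\varepsilon^2\Pi\nabla\chi_2,\qquad d_0=\chi_3\frac{W\cdot\nabla P}{\gamma p}-U\cdot\nabla\chi_2+\mu\varepsilon^2\chi_0,$$
with derivatives taken in $\xi$. The system to be solved in $\Omega$ is
$$W\cdot\nabla u=\nabla P/\hat\rho+F,\qquad W\cdot\nabla s=0,\tag{4.4}$$
$$\operatorname{div}u=d_0.\tag{4.5}$$
For $|\zeta|\ge2K^2$ it is (2.3). The volume source $\mu$ will be fixed by the energy balance of the core.

*4.2. The pressure equation.* We replace (4.5) by
$$W\cdot\nabla d_0-d_0+\partial_i(W+\xi)_j\,\partial_ju_i+\chi_3\big(d_0^2-(\operatorname{div}u)^2\big)=\operatorname{div}(\nabla P/\hat\rho+F).\tag{4.6}$$
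Subtracting (4.6) from the divergence of the first equation of (4.4), we see that $e_0=\operatorname{div}u-d_0$ satisfies
$$W\cdot\nabla e_0=\big(1-\chi_3(\operatorname{div}u+d_0)\big)e_0.\tag{4.7}$$
For $C^1$ fields this holds in distributions, and hence along trajectories. Where $|\zeta|\ge2K^2$ and (4.4) holds, (4.6) is equivalent to
$$\Big(\delta_{ij}-\frac{w_iw_j}{c^2}\Big)P_{ij}+\Big(\frac{2w}{c^2}+\nabla s\Big)\cdot\nabla P+\frac{2\,\nabla P\times(w^\perp\cdot\nabla u)}{|w|^2}-\frac{\gamma+1}{\rho c^4}(w\cdot\nabla P)^2=0.\tag{4.8}$$
Here we used $w\cdot\nabla w=\nabla P/\rho-w$ and $\rho|w|^2\det\nabla u=\nabla P\times(w^\perp\cdot\nabla u)$.

*4.3. The iteration set.* Fix small $r_0,x_0>0$. Let $\chi_4(x)$ fall from 1 to 0 on $[x_0,2x_0]$. Instead of $u$ we use the unknown
$$Z=u+\chi_4P\,(\xi-u_2),$$
which is smoother than $u$ at the sonic arc.

Let $f_0$ be the even quadratic tangent to the straight shock at $A_1$. We identify the domain belonging to $f$ with that belonging to $f_0$ by a diffeomorphism. We choose it to depend continuously on $f$, to be $C^{2,\alpha}$-close to the identity, to respect the reflections, to preserve $x$ near the sonic arc, and to be the identity away from the shock.

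Near the arc, let $y$ be the polar angle about $u_2$ in the fixed domain, measured from $A_1$ towards the wedge. Put $z=y+C_0x$. By (3.7) we can fix $C_0$ so that, for $x\le x_0$, we have $z\ge x$ in $\Omega$ and
$$z\le Cx,\quad\beta\cdot\nabla x<0,\quad\beta\cdot\nabla z<0\quad\text{on the shock}.\tag{4.9}$$
Define $\bar P=v/(\gamma+1)$, where $v(x,z)\ge0$ solves
$$x=\tfrac23v+\frac{v^3}{(B\varepsilon)^3z^2}.\tag{4.10}$$
Then $v\le\frac32x$, and $v$ is comparable to $\min(x,B\varepsilon x^{1/3}z^{2/3})$.

Put $\ell(x)=\min(x,\varepsilon x^{1/3})$. A *box* is a set $\{x_*/2<x<x_*,\ |y-y_*|<\sqrt{x_*}\}\cap\Omega$ with $x_*\le x_0$, rescaled to unit size in both directions. Let $|P|_k$ be the least number such that the $C^{k,\alpha}$ norm of $P$ is at most $|P|_k\,\ell(x_*)$ on each box, and at most $|P|_k\,\varepsilon$ on $\{x\ge x_0/2,\ r\ge r_0\}$. Let $\|g\|_{k;a}$ be the $C^{k,\alpha}$ norm of $g(a\,\cdot)$ on the annulus $1\le|\cdot|\le2$.

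The set $\mathcal K$ consists of all $(f,\lambda,P,Z,s,\omega)$, with $P,Z,s$ defined for $|\zeta|\ge K$, such that:

(a) $f$ is even, is tangent to $f_0$ at $\eta_1$, and $\|f-f_0\|_{C^{2,\alpha}}\le\varepsilon^{1/4}$. Also $\vartheta/C_*\le\lambda\le\vartheta/c_*$.

(b) $|P|_1\le M_0$, and $0\le P\le\bar P$ for $x\le x_0$.

(c) $\|(Z,s)\|_{C^{1,\alpha}(r\ge r_0)}\le\varepsilon^{1/4}$, and $Z-u_2$ and $s$ vanish with their gradients on the sonic arc.

(d) $\|u\|_{1;\varepsilon K^2}\le M_1\varepsilon$, and $\|(u,s,P)\|_{1;r}\le M_3\varepsilon$ for $\varepsilon K\le r\le2r_0$.

(e) $|\omega|\le\omega_*$, and $\int_A|\omega|\le M_2|A|^{1/2}$ for all measurable $A\subset\Lambda_{K^2}$. Also $|\zeta||\omega|\le M_2$ for $|\zeta|\ge K/4$, and $a\|\omega\|_{0;a}\le M_2$ for $K/2\le a\le K^2/2$.

This set is nonempty and convex. It is compact if we use the $H^{-1}$ norm for $\omega$ and uniform norms for the other components. The constants are chosen in the order
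$$r_0,\ x_0,\ c_*,\ C_*,\ B,\ M_0,\ M_1,\ M_2,\ M_3,\ n,\ K,\ \mu_0,\ \varepsilon .$$
Until Section 7.2, constants $C$ and $c$ in estimates do not depend on the last four.

*4.4. Freezing the coefficients.* Take an element of $\mathcal K$, and call its pressure component $\tilde P$.

For $r\ge r_0$ we use (4.8), with $w,\rho,c,s,\nabla u$ computed from this element. We keep $\chi_4$ times the quadratic term, and in the rest of that term we replace one factor $\nabla P$ by $\nabla\tilde P$. For $r\le r_0/2$ we expand (4.6), keep one unknown factor in each term that contains derivatives of $P$, and compute everything else from the given element. In between we take a fixed convex combination of the two forms, each normalized to have principal part $\Delta+O(r^2)\nabla^2$. The result is
$$a^{ij}P_{ij}+b\cdot\nabla P-q\,(W\cdot\nabla P)^2=h.\tag{4.11}$$
Here $q\ge0$ is supported in $x\le2x_0$, and $h$ is supported in $\varepsilon K\le r\le r_0$. For $r\le\varepsilon K$ the equation is $\Delta P=0$.

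We need bounds for the inner velocity. The gradient of the Green function of (4.1) is $O(|\zeta-\zeta'|^{-1})$, and is $O(|\zeta|^{1/2}|\zeta'|^{-3/2})$ when $|\zeta'|>2|\zeta|$. Summing over dyadic distances and using local elliptic estimates, we get from (d) and (e)
$$|V|\le CM_2\sqrt K,\qquad \int_{\Lambda_a}|V|^4\le CM_2^4a^2,\qquad\int_{\Lambda_a}|\nabla V|^{3/2}\le CM_2^{3/2}a^{1/2},\tag{4.12}$$
$$\|V\|_{1;a}\le CM_2\ \ (a\ge K),\qquad|\nabla V|\le\frac{CM_2}{|\zeta|}\Big(1+\log^+\frac K{|\zeta|-K/2}\Big)\ \ (|\zeta|>K/2).\tag{4.13}$$
Also $V$ is locally log-Lipschitz away from the tip, and its $W^{1,4}$ norm is bounded in terms of $K$.

It follows that for $r\le2r_0$ the matrix $a^{ij}=\delta_{ij}+O(r^2)$ is uniformly Lipschitz, that $\|b\|_{0;r}\le C$, and that
$$\|F\|_{1;r}\le CM_2\varepsilon,\qquad\|h\|_{0;r}\le C\varepsilon^2r^{-2}\big(M_3^2+M_2K\,\mathbf 1_{r\le4\varepsilon K}\big).\tag{4.14}$$

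## 5. The pressure in the intermediate field.

**Proposition 5.1.** *Equation (4.11) has a unique classical solution $P$, continuous on $\overline\Omega$, with (3.5) on the shock, $P=0$ on the sonic arc, and $P(A_2)=\lambda$. It satisfies (b), $|P|_2\le C$, $|P|\le C\varepsilon$, and*
$$0\le P\le\lambda+C\varepsilon^{5/4}\qquad(r\ge2r_0),\tag{5.1}$$
$$\|\nabla P\|_{1;r}\le C\varepsilon r^{1/2}+\frac{C\varepsilon^2}r\Big(M_2K+M_3^2\log\frac{2r}{\varepsilon K}\Big)\qquad(\varepsilon K\le r\le2r_0).\tag{5.2}$$
*The constants $C$ do not depend on $M_1,M_2,M_3$.*

The proof occupies this section. The domain and its three mirror images form a disc with a conical point at the tip. We flatten this point by the conformal map $\xi\mapsto\xi^{\pi/(\pi+2\varepsilon)}$. This preserves Laplace's equation near the tip, and distorts lengths by a bounded factor for $r\ge\varepsilon$.

*5.1. The source.* Let $\Phi_0$ be the Newtonian potential of $h$. By (4.14), $|\Phi_0|=O(\varepsilon^2\log^2\varepsilon)$, and $\|\nabla\Phi_0\|_{1;r}$ is bounded by the second term of (5.2).

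Let $\Phi_1$ solve (4.11) in $r<2r_0$, where the equation is linear, with zero boundary values. The source in the equation for $\Phi_1-\Phi_0$ is $O(\varepsilon^2|\log\varepsilon|/r)$ and is supported in $r\ge\varepsilon$. Therefore
$$\|\Phi_1-\Phi_0\|_{W^{2,4}}+\sup|\Phi_1|\le\varepsilon^{5/4}.\tag{5.3}$$

*5.2. Two barriers.* For $x\le x_0$ we have $W=(Z-u_2)-(1+\tilde P)(\xi-u_2)$ and $c^2=1-(\gamma-1)\tilde P+o(x)$. So (4.11) reads $\mathcal NP=0$, where
$$\begin{aligned}\mathcal NP={}&\big(2x-(\gamma+1)\tilde P+o(x)\big)P_{xx}+O(x)P_{xz}+(1+o(1))P_{zz}\\&+(1+o(1))P_x+O(1)P_z-(\gamma+1)\big((1+o(1))P_x+O(1)P_z\big)^2 .\end{aligned}\tag{5.4}$$
The terms $o(1)$ are as small as we wish if $x_0$, and then $\varepsilon$, are small.

Put $T=v^2/((B\varepsilon)^3z^2)$. From (4.10) we get $v_x=(\frac23+3T)^{-1}$ and
$$(2x-v)v_{xx}+v_x-v_x^2=-\big(\tfrac29+T+3T^2\big)v_x^3\le-\tfrac14v_x,$$
$$-2v_x\le xv_{xx}<0,\qquad0<v_z\le\frac{2xv_x}z,\qquad|xv_{xz}|\le3v_z,\qquad v_{zz}\le-\frac{v_z}{3z}.$$
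The last inequality holds because $B\varepsilon z^{2/3}=v(x-\frac23v)^{-1/3}$ is convex and increasing in $v$. Since $\tilde P\le\bar P$,
$$(\gamma+1)\mathcal N\bar P\le-\frac{v_x}5-\frac{v_z}{4z}+Cv_z<0 .$$
Indeed, the second term absorbs the third when $z\le1/(4C)$. Otherwise the first term does, because $x_0$ is small. By (4.9), $\beta\cdot\nabla\bar P<0$ on the shock. On the wedge the outward derivative of $\bar P$ is positive. We choose $B$ so that $\bar P\ge2\lambda$ on $x=x_0$.

At $A_2$ the matrix $a^{ij}$ is diagonal, by symmetry. Rescale the axes to make it the identity. Let $(\varrho,\theta)$ be polar coordinates about $A_2$, with $\theta=0$ along the inward normal. In a fixed neighborhood of $A_2$, the function
$$\Psi=\varrho^{3/4}\cos(7\theta/8)$$
is a strict supersolution comparable to $\varrho^{3/4}$. For $\eta>0$, $\beta$ is a negative multiple of $\nabla\varrho$ up to $O(\varrho)$. Hence $\beta\cdot\nabla\Psi<0$ on the shock near $A_2$.

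*5.3. Approximate solutions.* Let $\iota>0$ be small. Remove the strip $x<\iota$ and round off the corner. Choose a symmetric, strictly inward $C^{1,\alpha}$ field $\beta_\iota$ on the boundary which equals $\beta$ on the remaining shock for $\eta\ge\iota$. Impose
$$\beta_\iota\cdot\nabla P=c_\iota P+c_\iota'(P-\lambda).$$
Here $c_\iota,c'_\iota\ge0$ are supported within $O(\iota)$ of the sonic arc and of $A_2$, respectively.

Let $\Psi_\iota$ be $\Psi$ with its vertex moved a distance $\iota^2$ out of $\Omega$. Take $c_\iota$ and $c'_\iota$ so large on the modified parts of the boundary that $\beta_\iota\cdot\nabla\bar P<c_\iota\bar P$ and $\beta_\iota\cdot\nabla\Psi_\iota<c'_\iota\Psi_\iota$ wherever these barriers are used. Finally, replace $(W\cdot\nabla P)^2$ by its minimum with $1/\iota$. We now have a regular oblique derivative problem with a bounded nonlinearity. The linear theory [14, Section 6.7] and Schauder's theorem give a symmetric $C^{2,\alpha}$ solution.

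Suppose that a function $g=\pm P+\text{const}$ is nonnegative for $r\ge r_0$. Let $g_0>0$ be its value when $P=\lambda$. Comparison gives $g\ge g_0(1-C\Psi_\iota)$ near $A_2$. Harnack's inequality then gives
$$g\ge cg_0\quad\text{on }r=2r_0.\tag{5.5}$$

Let $M$ be the maximum of $P$ on $r\ge2r_0$. If $M>\lambda$, the maximum principle shows that it is attained on $r=2r_0$. Inside this circle $P-\Phi_1\le M$. So by (5.3) we may apply (5.5) to $g=M+\varepsilon^{5/4}-P$, and we get $M\le\lambda+C\varepsilon^{5/4}$.

If the minimum of $P$ on $r\ge2r_0$ were negative, the same argument would give $c\lambda\le\varepsilon^{5/4}$, which is false. This proves (5.1). Comparison now gives $P\le\bar P$ for $x\le x_0$, and $|P-\lambda|\le C\lambda\Psi_\iota$ near $A_2$. The truncation is inactive at a point of contact with $\bar P$, since $\nabla\bar P$ is bounded.

*5.4. Derivative estimates.* We use a two-dimensional estimate that does not require obliqueness.

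**Lemma 5.2.** *Let $g\in C^2$ solve a uniformly elliptic equation $a^{ij}g_{ij}+b\cdot\nabla g=0$ with bounded coefficients. Let the domain be a disc, or the part of a disc on one side of a $C^2$ curve on which $\beta\cdot\nabla g=0$, with $\beta$ a Lipschitz unit field. Then, for some $\alpha>0$, $\|\nabla g\|_{C^\alpha}\le C\operatorname{osc}g$ on the concentric disc of half the radius.*

**Proof.** Flatten the curve. The map $(\beta_1+i\beta_2)(\partial_1g-i\partial_2g)$ is $(K_1,K_2)$-quasiconformal, with $K_1\le C$ and $K_2\le C\sup|\nabla g|^2$. It is imaginary on the boundary, so it extends by Schwarz reflection. By [14, Theorem 12.3], its Hölder seminorm on smaller discs is at most $C\sup|\nabla g|$. Interpolation, as in [14, Theorem 12.4], completes the proof. ∎

On a box, $\mathcal P=P/x_*$ is bounded and satisfies $0\le\mathcal L\mathcal P\le C|\nabla\mathcal P|^2$. Here $\mathcal L$ is linear and uniformly elliptic, with coefficient bounds independent of $M_0$. Thus $\mathcal P$ is a subsolution and $-e^{-C\mathcal P}$ is a supersolution, and the weak Harnack inequality gives an interior Hölder estimate. On the shock, $\mathcal P\le C\varepsilon$ by (4.9–10). So $0\le\mathcal P\le C(\varepsilon+\text{distance to the shock})$. Consequently $\mathcal P$ has small oscillation on all small discs, up to the shock.

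This bounds the gradient. Maximize $|\nabla\mathcal P|$ times the distance to the sides of a slightly larger box, and let $g_*$ be the size of the gradient at the maximum point. If the maximum is large, then $|\nabla\mathcal P|\le2g_*$ on the disc of radius $1/g_*$ about that point. After rescaling this disc, the quadratic term is a bounded drift. Lemma 5.2 gives $1\le C\operatorname{osc}\mathcal P$, a contradiction.

The quadratic term is therefore a bounded drift on every box. The same argument applies for $x\ge x_0/2$, where $P=O(\varepsilon)$. Lemma 5.2 yields $|P|_1\le C$ with $C$ independent of $M_0$. This fixes $\alpha$ and $M_0$.

The rescaled coefficients are bounded in $C^\alpha$. For the terms $(Z-u_2)/x$ and $s/x$, this follows by interpolating between the bound $Cx_*^\alpha$ for their size and the bound $Cx_*^{\alpha-1/2}$ for their rescaled gradients. In two dimensions every nonvanishing real field $\beta$ satisfies the complementing condition. So the Schauder estimates of [1] give $|P|_2\le C$.

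These estimates hold away from the modified parts of the boundary, uniformly in $\iota$. Let $\iota\to0$ along a sequence. In the limit $|P-\lambda|\le C\varrho^{3/4}$ near $A_2$. Rescaled Schauder estimates give $|\nabla^2P|\le C\varrho^{-5/4}$, so $P\in W^{2,3/2}$ there. The $L^p$ and Schauder regularity theories for elliptic boundary problems [1] show that $P$ is $C^{2,\alpha}$ up to $A_2$, and the estimates above then apply there too.

By (5.3), $P-\Phi_0$ is $O(\varepsilon)$ in $W^{2,4}\subset C^{1,1/2}$ near the tip. Its gradient vanishes at the tip by symmetry. Schauder estimates on annuli now give (5.2).

Finally, the difference of two solutions satisfies a homogeneous linear equation and vanishes at $A_2$ and on the sonic arc. It is zero by the maximum principle and Hopf's lemma. This proves Proposition 5.1.

## 6. Solutions in the intermediate field.

We define a map of $\mathcal K$ into itself. Its new pressure is the one just found.

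*6.1. The new shock.* On the old shock put $\kappa=G\cdot\nabla P/|G|^2$. On boxes that meet the shock we have $z\le C\sqrt x$, so $P\le C\varepsilon x^{2/3}$. Hence on the shock $|P_y|\le C\varepsilon x^{1/6}$, and the derivative of $P_y$ along the shock is at most $C\varepsilon x^{-5/6}$. By (3.5) and (3.7), the same holds for $P_x$. Therefore
$$\|\kappa\|_{C^\alpha}\le C\varepsilon,\qquad\kappa(A_1)=0.\tag{6.1}$$

Let $J$ be the integral of $\kappa$ from $A_2$ to $A_1$ with respect to arc length. We use $\partial_\tau P=\kappa w_\tau p_\sigma$ and $w_\tau=-\eta(1+o(1))$, and integrate by parts. With $p_\sigma$ evaluated at the normal reflection, this gives
$$p_\sigma J=\frac\lambda{\eta_1}+\int_0^{\eta_1}\frac{\lambda-P}{\eta^2}\,d\eta+o(\varepsilon).\tag{6.2}$$
Near $A_2$, Lemma 5.2 gives $|\kappa|\le C\lambda$. So $|P-\lambda|\le C\lambda\eta^2$ on the shock. By (5.1), the negative part of the integrand contributes only $O(\varepsilon^{9/8})$. Hence $c_*\lambda\le J\le C_*\lambda$, with constants that depend only on the normal reflection. These are the constants in (a).

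The new $\lambda$ is $\lambda\vartheta/J$. The new shock is the curve through $A_1$ whose angle is
$$\phi(\eta)=\frac\vartheta J\int_0^\eta\kappa\sqrt{1+f'^2}\,d\eta .$$
Both satisfy (a).

*6.2. The new velocity and entropy.* Solve (4.4) along the trajectories of the old $W$, with the old $\hat\rho$ and $F$ and the new $P$. On the sonic arc prescribe state (2). On the old shock prescribe the values that (3.1) gives on the new shock at the same $\eta$. By (6.1), the resulting shock data for $(Z-u_2,s)$ are $O(\varepsilon)$ in $C^{1,\alpha}$ and vanish at $A_1$ with their derivatives.

For $x\le x_0$ we have $W\cdot\nabla x=1+O(x)$, so we may use $x$ as time. The slope $dy/dx$ of the trajectories is Lipschitz, and is $C^{1,\alpha}$ in $y$ uniformly in $x$. Extend it across the shock, and label each trajectory by its value $a$ of $y$ at $x=0$. Then $(x,a)$ are $C^{1,\alpha}$ coordinates. The trajectory $a$ enters $\Omega$ at $x=x_e(a)$. Here $x_e=0$ for $a\ge0$, and $x_e$ is $C^{1,\alpha}$ for $a\le0$ by transversality.

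We have
$$W\cdot\nabla Z=\nabla P/\hat\rho+(W\cdot\nabla P)(\xi-u_2)+PW,$$
and the leading multiples of $P_x$ cancel on the right. Along trajectories, therefore,
$$dZ/dx=g=O(x)P_x+O(1)P_y+O(1)P,$$
with coefficients as regular as the slope. From $|P|_2\le C$ we get
$$|g|\le C\ell x^{-1/2},\qquad|\nabla g|\le C\ell x^{-3/2},\qquad\|g(x,\cdot)\|_{C^{1,\alpha}}\le C\ell x^{-1-\alpha/2}\le C\varepsilon x^{-3/4}.$$
The first two bounds give $\|g\|_{C^\alpha}\le C\sup\ell x^{-2/3}\le C\sqrt\varepsilon$.

If $Z_e(a)$ denotes the data, then
$$\partial_aZ=Z_e'-x_e'\,g(x_e,a)+\int_{x_e}^x\partial_ag\,dx .$$
The first two terms vanish at $a=0$ and are $O(\varepsilon)$ in $C^\alpha$, by Section 6.1. The third is $O(\varepsilon)$ in $C^\alpha$ by the last bound on $g$. The entropy is treated in the same way, with $g=0$. Thus $(Z,s)$ is $O(\sqrt\varepsilon)$ in $C^{1,\alpha}$ near the arc, vanishes there as (c) requires, and is $O(\varepsilon)$ in $C^{1,\alpha}$ on $x=x_0$.

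In the rest of $\Omega$ we use $-\log r$ as time. For $r\le2r_0$, the slope of the trajectories in logarithmic polar coordinates has $C^{1,\alpha}$ norm $O(M_3\varepsilon/r)$. Its integral over $r\ge\varepsilon K$ is $O(M_3/K)$. Hence $\|(u,s)\|_{1;r}$ is at most $C\varepsilon$ plus $C$ times the sum of the norms of $\nabla P$ and $F$ over the larger dyadic annuli. By (4.14) and (5.2),
$$\|(u,s,P)\|_{1;r}\le C\varepsilon\Big(1+M_2+\frac{M_3^2}K\Big),\qquad\|u\|_{1;\varepsilon K^2}\le C\varepsilon\Big(1+\frac{M_2+M_3^2}K\Big).$$
So (c) and (d) hold if $M_1$, $M_3/M_2$ and $K$ are large. For $r<\varepsilon K$ we have $\nabla P=O(r^{1/2})$, so $u$ stays bounded at the tip.

*6.3. The new vorticity.* Solve (4.3) along the trajectories of the old $V-\zeta$, with the old data. This field has divergence $-2$ and enters $\Lambda_{K^2}$ through the arc. Trajectories that meet the tip fill a null set, since the flux through small circles tends to zero.

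Let $T(\zeta)$ be the time since entry. Then $|\{T>t\}|=e^{-2t}|\Lambda_{K^2}|$. In particular the solution is defined and continuous on an open set of full measure. It is a distributional solution, because the flow has Jacobian $e^{-2t}$.

The choice of $H$ gives $|\omega|\le\omega_*$. The entry data are at most $CM_1K^{-2}$, and $|H(\omega)|\le|\omega|$. Hence
$$\int_A|\omega|\le\frac{CM_1}{K^2}\int_Ae^T+\sup|S_0|\int_0^\infty e^t\min\big(|A|,e^{-2t}|\operatorname{supp}S_0|\big)dt\le(CM_1+2)|A|^{1/2}.$$
For $|\zeta|\ge K/4$, (4.12) shows that trajectories move inward and that $e^T\le CK^2/|\zeta|$. So $|\zeta||\omega|\le CM_1$ there.

The bound (4.13) for $\nabla V$ has integral $O(M_2/K)$ along trajectories in $|\zeta|>K/2$. In that region, $T$ and the entry angle are therefore uniformly Lipschitz in logarithmic polar coordinates. This gives $a\|\omega\|_{0;a}\le CM_1$. Thus (e) holds if $M_2/M_1$ is large.

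*6.4. Fixed points.* Each of the problems just solved has a unique solution. By compactness, the map is continuous in the element of $\mathcal K$ and in $\mu$. For $\omega$ this uses the convergence of almost every trajectory.

Browder's theorem [2] states that, for a continuous family of self-maps of a compact convex set depending on a parameter in a compact interval, there is a connected set of fixed points on which the parameter takes every value. Let $\mathcal C$ be such a set.

At a fixed point $J=\vartheta$, so $\kappa$ is the curvature of the shock and $\nabla P=\kappa G$. By (3.2), $p$ and the pressure in (3.1) have the same tangential derivative. They agree at $A_1$, so all of (3.1) holds.

By (3.4), $e_0=0$ on the shock. At the sonic arc, both $\operatorname{div}u$ and $d_0$ equal $P_x+O(x^\alpha)$, so $e_0\to0$. Now (4.7) gives (4.5).

It remains to match the inner and outer flows. On $K\le|\zeta|\le K^2$, (4.3) says that $(V-\zeta)\cdot\nabla V$ is curl free. So $\Pi$ extends to this region, with $(V-\zeta)\cdot\nabla V+\nabla\Pi=0$.

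**Lemma 6.1.** *At a fixed point, $d=u-(1-\chi_2)U$ vanishes and $\pi_0=p-(1-\chi_2)\varepsilon^2\Pi$ is constant for $|\zeta|\le K^2$.*

**Proof.** By (4.4–5),
$$W\cdot\nabla d+\nabla\pi_0=-(1-\chi_2)\,d\cdot\nabla U,\qquad\operatorname{div}d=0 .$$
Both $\operatorname{div}W+2$ and $(1-\chi_2)\nabla U$ are $O(M_3/K)$. Multiplying by $d$ and integrating gives
$$\int_{|\zeta|=K^2}\big(\tfrac12W_r|d|^2+\pi_0d_r\big)\le-\tfrac12\int|d|^2,$$
where subscripts denote polar components.

On the arc, each of the two flows satisfies
$$w_r\operatorname{curl}w+r^{-1}\partial_\theta\big(p+\tfrac12|w|^2\big)+w_\theta=0 .$$
By (4.1) and (4.3), they have the same first and last terms. Thus $d_\theta=0$ and $\pi_0=\text{const}-W_rd_r+\frac12d_r^2$ there. Since $\int d_r=0$, the left side of the inequality equals $\frac12\int(d_r-W_r)d_r^2$. This is nonnegative because the inner flow enters through the arc. Hence $d=0$. ∎

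## 7. Inner-field solutions.

*7.1. The strain is large.*

**Lemma 7.1.** *There is an $n$ such that, for every large $K$, every $\mu_0$ and all sufficiently small $\varepsilon$, each fixed point has $\Theta=\sum_{i\le n}\theta_i\ge1$.*

**Proof.** We first show that vorticity reaches the core. Since $J=\vartheta\ge\varepsilon$, (6.1) and (3.3) give a point of the shock with $x\ge c$ at which $|\operatorname{curl}u|\ge c\varepsilon$. Follow its trajectory down to $|\zeta|=K^2$. This takes a time $O(|\log\varepsilon|)$. By the curl of (4.4),
$$W\cdot\nabla(r\operatorname{curl}u)=O(\varepsilon/r)\,r\operatorname{curl}u+O(\varepsilon^2).$$
So $|\zeta||\omega|\ge c$ somewhere on $|\zeta|=K^2$.

Suppose the lemma is false. Then there are fixed points with $n\to\infty$, $K\to\infty$, $\varepsilon\to0$ and $\int Y_i:\nabla V<N+1$ for all $i\le n$. By (4.12), along a subsequence $V$ converges in $L^4_{\rm loc}$ and $\omega$ converges weakly in $L^{3/2}_{\rm loc}$.

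Both $S_0$ and $H(\omega)-\omega$ tend to zero in $L^1$, the latter by (e). So the limit, reflected to the whole plane, satisfies
$$\operatorname{div}\big((V-\zeta)\omega\big)+\omega=0 .$$
By the density of the $Y_i$, the symmetric gradient of the limit $V$ is bounded. Korn's inequality gives $\nabla V\in L^q_{\rm loc}$ for all $q<\infty$. The commutator lemma of [10] then yields
$$\operatorname{div}\big((V-\zeta)\omega^4\big)=2\omega^4 .$$
By (4.12) and the Sobolev inequality on circles, every interval $(a,2a)$ contains a set of radii of positive measure on whose circles $|V|\le C$. For large $a$ the field $V-\zeta$ points inward on these circles. Integrating over the enclosed discs gives $\omega\equiv0$.

On the other hand, along a further subsequence, $K^2\omega(K^2\,\cdot)$ converges uniformly on $\frac12\le|\cdot|\le1$ to a nonzero function. Choose a test function $\varphi$, supported in the interior of this part of the quadrant, whose pairing with the limit is nonzero. Along the sequence put
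$$I(a)=a^{-1}\int\omega\,\varphi(\zeta/a)\,d\zeta .$$
Testing (4.3) with $\varphi(\zeta/a)$ and using (4.12), we get
$$a^2|I'(a)|\le\frac Ca\int_{\Lambda_a}|\omega||V|+C\le C .$$
Hence $|I(a)-I(K^2)|\le C/a$. For a fixed large $a$, $I(a)$ does not tend to zero. This contradicts $\omega\equiv0$. ∎

Fix this $n$, and with it $\delta$. By (4.2),
$$\int|R_0|\le\delta\Theta,\qquad\mathcal D:=-\int R_0:\nabla V\ge N\delta\Theta .\tag{7.1}$$

*7.2. The composite flow.* From now on, $u=U$ and $p=\varepsilon^2\Pi+\text{const}$ for $|\zeta|\le K^2$. There $s$ is transported from the arc by $V-\zeta$, and $\rho$ is determined by $p$ and $s$. By Lemma 6.1 this agrees with the previous flow for $|\zeta|\ge4K$.

We must still extend $\Pi$ to the tip. The function $H(\omega)-\omega$ is supported in $\Lambda_{K/4}$, and by (e) its $L^{3/2}$ norm is $O(\omega_*^{-1/3})$. We use Bogovskii's operator [12, Section III.3], a linear right inverse of the divergence from mean-zero functions in $W_0^{k,q}$ to $W_0^{k+1,q}$ on a bounded Lipschitz domain. Apply it in the disc of radius $K$, after placing a compensating mass outside $\Lambda$. This gives a field $g_0$ supported in that disc with
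$$\operatorname{curl}g_0=H(\omega)-\omega\ \text{ in }\Lambda,\qquad\|g_0\|_{L^6}\le C\omega_*^{-1/3}.$$
By (4.3), $\Pi$ extends to a $W^{1,4}$ function such that
$$(V-\zeta)\cdot\nabla V+\nabla\Pi+\operatorname{div}R_0=g_0 .$$

We call $\Lambda_{3K^2}$ the *core*. Below, integrals are over the core with respect to $d\zeta$, and residuals are measured in $L^4(d\zeta)$. Constants in $O(\cdot)$ may now depend on $K$ and $\mu_0$. We write $o_K$ for quantities bounded by a fixed power of $K$ times $Ce^{-\sqrt K/3}$.

Define $e$ by $\operatorname{div}u+w\cdot\nabla p/(\gamma p)=\varepsilon^2e$. Then
$$\varepsilon^2e=(1-\chi_3)\frac{w\cdot\nabla p}{\gamma p}+\mu\varepsilon^2\chi_0,\qquad\Big|\int e-\mu\Big|\le C(K),\tag{7.2}$$
where $C(K)$ does not depend on $\mu_0$. The composite flow satisfies
$$\begin{aligned}\operatorname{div}(\rho w)+2\rho&=r_1=\varepsilon^2e+O(\varepsilon^3),\\ \operatorname{div}(\rho w\otimes w+pI+\varepsilon^2R_0)+3\rho w&=r_2=\varepsilon g_0+O(\varepsilon^2),\\ \operatorname{div}(Ew+pu)+2E&=r_3=\varepsilon^2\Big(\frac e{\gamma-1}+V\cdot(g_0-\operatorname{div}_\zeta R_0)\Big)+O(\varepsilon^3),\\ \operatorname{div}(\rho sw)+2\rho s&=r_4=O(\varepsilon^3).\end{aligned}\tag{7.3}$$
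The residuals vanish outside the core.

*7.3. A subsolution.* We shall replace (7.3) by exact balance laws with the following densities and fluxes. Here $R$ is a symmetric matrix and $E^*=E+\frac12\operatorname{tr}R$.
$$\begin{array}{lll}\text{mass:}&\rho,&\rho u;\\ \text{momentum:}&\rho u,&\rho u\otimes u+pI+R;\\ \text{energy:}&E^*,&(E^*+p)u+Ru+Q;\\ \text{entropy:}&\rho s-D,&(\rho s-D)u+\Sigma .\end{array}\tag{7.4}$$

By Bogovskii's operator and scaling, a mean-zero residual of size $O(\varepsilon^2)$ is the $\xi$-divergence of a continuous field of size $O(\varepsilon^3)$ which vanishes on the boundary of the core.

There is a similar linear inverse for symmetric matrices, with no moment condition, when test fields are tangent to the walls. To see this, first subtract divergences of fields $\varphi_iI$, with $\varphi_i$ supported near points of the walls. Normal forces on two non-parallel walls produce every total force and torque, so these moments can be removed. Next invert the divergence row by row, obtaining a matrix $\mathsf B$. The function $\mathsf B_{21}-\mathsf B_{12}\in W^{1,4}_0$ has mean zero, so it is the divergence of some $\mathsf v\in W_0^{2,4}$. Adding $\nabla^\perp\mathsf v_i$ to the $i$-th row makes $\mathsf B$ symmetric.

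In the core put
$$k=20|R_0|+\delta K^{-5},\qquad D=\varepsilon^2k,\qquad p_*=p-D,\qquad\rho_*=\rho+c_0,$$
where the constant $c_0$ is such that $r_1+2c_0$ has mean zero. Outside the core we change nothing. We treat the four laws in turn.

*Mass.* Define $u_*$ by $\rho_*(u_*-\xi)=\rho w+B_1$, where $\operatorname{div}B_1=-r_1-2c_0$. Then mass is conserved, and $u_*-u=O(\varepsilon^3)$.

*Momentum.* Invert the divergence on $-r_2-3B_1$, and subtract the change of $\rho w\otimes w$, which is $O(\varepsilon^4)$. Momentum is then conserved, with
$$R=\varepsilon^2(kI+R_0+R_1),\qquad|R_1|\le o_K+O(\varepsilon).$$
For large $K$ and small $\varepsilon$, it follows that $|R-DI|<D/10$.

*Energy.* Since $R_0$ is traceless, the energy density has changed by
$$E'=\varepsilon^2\Big(\frac{\gamma-2}{\gamma-1}k+o_K\Big)+O(\varepsilon^3).$$
The energy flux can be corrected within the core provided that
$$0=\varepsilon^{-2}\int(r_3+2E')=\frac1{\gamma-1}\int e-\mathcal D+\frac{2(\gamma-2)}{\gamma-1}\int k+o_K+O(\varepsilon).\tag{7.5}$$
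The integral $\int(r_3+2E')$ is continuous on $\mathcal C$. Indeed, along a convergent sequence of fixed points, $u$ and $p$ converge uniformly, their gradients converge weakly in $L^4$, and $s$ converges almost everywhere.

By (7.2), if $\mu_0$ is large in terms of $K$, this integral has opposite signs at $\mu=\pm\mu_0$. Since $\mathcal C$ is connected, (7.5) holds at some fixed point, and we use that one. Adding to $Ew+pu$ a field with divergence $-r_3-2E'$ gives conservation of energy, with $Q=O(\varepsilon^3)$.

*Entropy.* The entropy density has changed by $S'=-2D-c_0+O(\varepsilon^3)$. By (7.5),
$$\varepsilon^{-2}\int(r_4+2S')=\int e-4\int k+O(\varepsilon)=(\gamma-1)\mathcal D-2\gamma\int k+o_K+O(\varepsilon).$$
For large $K$ we have $\int k\le21\delta\Theta$. By (7.1), Lemma 7.1 and the choice of $N$, the right side is at least $\delta/2$. We correct the entropy flux so that the entropy production in the core equals the mean of $r_4+2S'$, which is positive. Then $\Sigma=O(\varepsilon^3)$.

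The corrections add no flux through the arc of the core, and only a normal stress on the walls. Hence the self-similar fields $(\rho_*,u_*,p_*,R,Q,D,\Sigma)$ satisfy the three conservation laws and the entropy inequality for (7.4) in all of $\Lambda$, with the initial and boundary conditions. In the core,
$$0<D\le L\varepsilon^2,\qquad|R-DI|<D/10,\qquad|Q|+|\Sigma|<LD^{3/2},\tag{7.6}$$
with $L$ independent of $\varepsilon$. All the fields are continuous on an open set of full measure.

*7.4. The exact solution.* Apply Theorem A of the Appendix in the set $\{X\in\Lambda:\ 1<t<2,\ |X|<3K^2\varepsilon t\}$. Repeat the resulting perturbation in all dyadic dilates of this set. The sum of these perturbations is bounded and solves the homogeneous balance laws in $\mathbb R^3$. So it preserves the weak equations, the entropy inequality, and the initial and boundary conditions. It removes $R,Q,D,\Sigma$, and changes $\rho_*$ and $u_*$ by $O(\varepsilon)$.

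## 8. Conclusions.

**Theorem.** *Let $\gamma>1$, and let the incident shock have any strength. There are positive $\varepsilon_0,C,\alpha$ such that, for $0<\varepsilon<\varepsilon_0$, the reflection problem for (2.1–2) with wedge half-angle $\pi/2-\varepsilon$ has a global entropy solution with the following properties.*

*(I) For $X/t\notin\Omega$ it consists of the states (0), (1), (2) of Section 3. The reflected shock $A_0A_1A_2$ is a compressive $C^{2,\alpha}$ curve. It is straight from $A_0$ to $A_1$, and then turns through the angle $\vartheta=k_0\varepsilon+o(\varepsilon)$ to meet the axis perpendicularly.*

*(II) In $\Omega\cap\{|\xi|>C\varepsilon\}$ it is a classical self-similar solution with $|u-\xi|<c$. It is Lipschitz up to the shock and the sonic arc, and joins state (2) continuously. Its vorticity is not identically zero, and its entropy is not constant.*

*(III) For almost all $(t,X)$ with $X/t\in\Omega$, the core included,*
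$$|\rho-\rho_2|+|u-u_2|+|p-p_2|\le C\varepsilon .$$
*The pressure is self-similar everywhere, and the whole solution is invariant under $(t,X)\mapsto(2t,2X)$.*

*(IV) As $\varepsilon\to0$, $(p_2-p)/\varepsilon$ converges locally uniformly in $\{|\xi|<1,\ -m_0<\xi_1<0,\ \eta>0\}$ to the unique solution of the linearized problem. This is the equation*
$$(\delta_{ij}-\xi_i\xi_j)P_{ij}-2\xi\cdot\nabla P=0,$$
*with $P=0$ on the sonic arc, zero normal derivative on the walls, and, on the shock, (3.5–6) and $\int G\cdot\nabla P/|G|^2\,d\eta=k_0$.*

**Proof.** Existence and (III) were shown in Section 7. Part (I) follows from Sections 3, 6.1 and 6.4.

In (II), the regularity follows from $|P|_2\le C$ and Section 6.2. Near the sonic arc we have $1-|w|^2/c^2=2x-(\gamma+1)P+o(x)\ge x/4$. Elsewhere in $\Omega$, subsonicity follows from (III). The last assertion of (II) follows from (3.2–3), since $\kappa\not\equiv0$.

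For (IV), Proposition 5.1 and (6.1) show that $P/\varepsilon$ is precompact and that each limit solves the stated problem. By the maximum principle, a solution of the equation and the homogeneous boundary conditions is determined by its value at $A_2$. These solutions thus form a space of dimension at most one, and the condition on the integral singles out one of them. ∎

## Appendix. Removal of the turbulent fluxes.

We call a bounded function *piecewise continuous* if it is continuous on an open set of full measure.

**Lemma A.1.** *For each $L\ge1$ there are $a_0$ and $C$ with the following property. Let $0<a<a_0$, $0\le H\le L$, $r,d\in[a^2/L,La^2]$ and $|q|,|\sigma|\le La^3$. Then there are finitely valued random variables $\theta,v$, bounded by $Ca$, such that $\mathbb E\theta=\mathbb Ev=0$ and*
$$\mathbb Ev^2=r,\quad\mathbb E\log(1+\theta)=-d,\quad\mathbb E\,v\log(1+\theta)=\sigma,\quad\mathbb E\big(\tfrac12v^3+H\theta v\big)=q .$$

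**Proof.** Put $l=\theta-\log(1+\theta)$. We need the vector
$$\Big(\frac\theta a,\ \frac va,\ \frac{v^2}{a^2},\ \frac l{a^2},\ \frac{v\log(1+\theta)}{a^2},\ \frac{v^3/2+Hvl}{a^3}\Big)$$
to have mean $(0,0,r/a^2,d/a^2,\sigma/a^2,(q-H\sigma)/a^3)$. As $a\to0$, this vector, as a function of $(\theta/a,v/a)$, converges locally uniformly to
$$(\theta,v)\mapsto\big(\theta,\ v,\ v^2,\ \tfrac12\theta^2,\ \theta v,\ \tfrac12(v^3+Hv\theta^2)\big).$$
Consider the convex hull of the range of this map. Its closure contains every point whose first five entries are moments with positive definite covariance. Indeed, a mass of order $t^{-3}$ at $(0,\pm t)$ changes the last entry by any desired amount, and its effect on the others tends to zero as $t\to\infty$. These points form an open set, so they are interior to the hull.

The required means stay in a compact subset of this open set. That subset is interior to the hull of finitely many values of the map, and this property is stable under small perturbations of the map. Compactness in $H$ finishes the proof. ∎

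Keep $p$ fixed. The densities and fluxes in (7.4) are then described by $\mathsf z=(\rho,\mathsf m,\mathsf M,\mathsf F,\mathsf S,\mathsf G)$. Here $\mathsf m=\rho u$, $\mathsf M=\rho u\otimes u+R$, $\mathsf F$ is the energy flux, and $\mathsf S,\mathsf G$ are the entropy density and flux. Perturbations of $\mathsf z$ must solve
$$\rho_t+\operatorname{div}\mathsf m=0,\quad\mathsf m_t+\operatorname{div}\mathsf M=0,\quad\tfrac12(\operatorname{tr}\mathsf M)_t+\operatorname{div}\mathsf F=0,\quad\mathsf S_t+\operatorname{div}\mathsf G=0.\tag{A.1}$$
Call two states *compatible* if their difference satisfies the jump conditions for (A.1) across a plane with normal $\mathsf N=(-\mathsf c,\mathsf n)$, $|\mathsf n|=1$.

**Lemma A.2.** *Let $\mathsf z_0$ lie on the segment between two compatible states. In any cube there is a piecewise continuous solution $\mathsf z'$ of (A.1) in $\mathbb R^3$, supported in the cube, such that $\mathsf z_0+\mathsf z'$ is almost everywhere as close as we wish to one of the two states.*

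**Proof.** Let $\bar{\mathsf z}$ be the difference of the two states. For $A\in\mathbb R^3$ with $A\perp\mathsf N$, put
$$\mathcal A=|\mathsf N|^{-2}\big(A(\mathsf N\cdot\nabla_{t,X})-\mathsf N(A\cdot\nabla_{t,X})\big).$$
Then $\mathcal A\varphi$ is divergence free in space-time for every $\varphi$. The symmetric $3\times3$ matrix formed from $(\bar\rho,\bar{\mathsf m},\bar{\mathsf M})$ annihilates $\mathsf N$, so it is a sum of terms $\pm A\otimes A$.

Define $(\rho,\mathsf m,\mathsf M)$ by $\sum\pm\mathcal A\otimes\mathcal A\,\partial_{\mathsf n}\varphi$. Then $\frac12\operatorname{tr}\mathsf M=\partial_{\mathsf n}\mathsf e$, where $\mathsf e$ is a second order expression in $\varphi$. Put
$$\mathsf F=-\mathsf e_t\mathsf n+(\bar{\mathsf F}\cdot\mathsf n^\perp)\nabla^\perp\partial_{\mathsf n}^2\varphi,\qquad(\mathsf S,\mathsf G)=\mathcal A\,\partial_{\mathsf n}^2\varphi\ \text{ with }A=(\bar{\mathsf S},\bar{\mathsf G}).$$
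This third order operator produces solutions of (A.1). It sends $\varphi(\mathsf N\cdot(t,X))$ to $\bar{\mathsf z}\varphi'''$.

Apply it to a cutoff times a rapidly oscillating periodic profile, whose third derivative is a smoothed two-valued function of mean zero. The result stays near the segment, and is near its ends on an open set of at least half the measure of the cube. Fill the rest, up to a null set, with small cubes on which the state is nearly constant, and repeat with summable errors. ∎

**Theorem A.** *For each $L\ge1$ there are $a_0$ and $C$ with the following property. Let $(\rho,u,p,R,Q,D,\Sigma)$ be piecewise continuous on an open set $\mathcal O\subset\mathbb R^3$, with $\frac12<\rho<2$, $\frac12<\gamma p<2$ and*
$$0<D<a_0^2,\qquad|R-DI|<D/10,\qquad|Q|+|\Sigma|<LD^{3/2}.\tag{A.2}$$
*Then there is a bounded solution of (A.1) in $\mathbb R^3$, vanishing outside $\mathcal O$, whose addition makes $R,Q,D,\Sigma$ vanish almost everywhere. It changes $\rho$ and $u$ by at most $C\sqrt D$.*

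**Proof.** We first split a single state satisfying (A.2). Rotations and Galilean transformations preserve compatibility, so we may assume that $u=0$ and that $R$ is diagonal. Put $D_1=D/8$ and $\Gamma=\gamma/(\gamma-1)$.

Use Lemma A.1, with $a=\sqrt D$ and a larger $L$, to find mean-zero $\theta,v$ with
$$\rho\,\mathbb Ev^2=R_{11}-D_1,\qquad\rho\,\mathbb E\log(1+\theta)=-\tfrac12D,\qquad\rho\,\mathbb E\,v\log(1+\theta)=\Sigma_1,$$
$$\tfrac12\rho\,\mathbb Ev^3+\big(\Gamma p+\tfrac32D_1+\tfrac12R_{22}\big)\mathbb E\theta v=Q_1 .$$
To each value of $(\theta,v)$ attach the state
$$\rho'=\frac\rho{1+\theta},\quad u'=ve_1,\quad R'=\operatorname{diag}(D_1,R_{22}),\quad Q'=Q_2e_2,\quad D'=\frac D{2(1+\theta)},\quad\Sigma'=\Sigma_2e_2 .$$
Give it a weight equal to $1+\theta$ times its probability. By (7.4), these states average to the given one. They all have the same fluxes in the direction $e_2$, so they and their averages are mutually compatible.

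For each of them use Lemma A.1 again, to find mean-zero $\theta',v'$ with
$$\rho'\mathbb Ev'^2=R_{22}-D_1,\qquad\rho'\mathbb E\log(1+\theta')=D_1-D',\qquad\rho'\mathbb E\,v'\log(1+\theta')=\Sigma_2,$$
$$\tfrac12\rho'\mathbb Ev'^3+(\Gamma p+2D_1)\mathbb E\theta'v'=Q_2 .$$
In the same way, it is the average of the states
$$\rho''=\frac{\rho'}{1+\theta'},\quad u''=ve_1+v'e_2,\quad R''=D_1I,\quad D''=\frac{D_1}{1+\theta'},\quad Q''=\Sigma''=0,$$
which have the same fluxes across a line with normal $e_1$ and speed $v$. These final states satisfy (A.2). Moreover $D''<D/4$ and $|\rho''-\rho|+|u''-u|<C\sqrt D$.

Fill $\mathcal O$, up to a null set, with disjoint cubes on which the given fields are nearly constant. In each cube, realize the two splittings by finitely many successive applications of Lemma A.2. The conditions just listed are open. So we obtain piecewise continuous fields which satisfy (A.2), in which $D$ is at most a quarter of its former value, and in which $\rho$ and $u$ have changed by at most $C\sqrt D$.

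Now iterate. The changes are summable in $L^\infty$, and $\rho$ stays in $(\frac14,4)$ if $a_0$ is small. The limit has the required properties. ∎
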